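# The total rank conjecture for all Noetherian rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Avramov's total rank conjecture for every commutative Noetherian ring: a nonzero finitely generated module of finite projective dimension and codimension $c$ has total Betti number at least $2^c$. The conjecture was open in mixed characteristic. Over any local ring, equality holds only for quotients by regular sequences. As a consequence we answer the question of Avramov, Buchweitz and Sally on Bass numbers, and determine its extremal cases.

## 1. Introduction

Rings are commutative, and local rings are Noetherian.

Let $N\ne0$ be a finitely generated module of dimension $n$ and finite injective dimension over a ring of dimension $d$. Avramov, Buchweitz and Sally [ABS, §2] proved that its Bass numbers satisfy $\sum_i\mu^i(N)\ge 2^{d-n}$ when the ring is standard graded and $N$ is graded of odd multiplicity. They asked whether this inequality holds for all such $N$ over every local ring.

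Their question is the injective form of Avramov's *total rank conjecture* [AB]. This predicts $\sum_i\beta_i(M)\ge2^c$ for a nonzero finitely generated module $M$ of finite projective dimension whose annihilator has height $c$. It is the sum of the Buchsbaum–Eisenbud–Horrocks inequalities $\beta_i(M)\ge\binom ci$, which remain open.

### Previous results

* Walker [Wa] proved the conjecture for rings of odd prime characteristic. He also proved it for Cohen–Macaulay quasi-Roberts rings, such as complete intersections, in which $2$ is invertible. For the latter rings he determined the case of equality.
* VandeBogert and Walker [VW] proved it for all rings containing a field. They determined the case of equality over Cohen–Macaulay quasi-Roberts rings of characteristic $2$. They left mixed characteristic open, and obtained the bound $2^{c-1}$ in residue characteristic $2$.
* For arbitrary finite free complexes with finite length homology the bound fails in residue characteristic different from $2$ [IW]. VandeBogert [Va] recently proved it for such complexes over regular rings of characteristic $2$.

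In particular, the conjecture was open even for the rings $\mathbb Z_2[[x_2,\dots,x_d]]$.

### New results

**Theorem A.** *Let $R$ be a Noetherian ring and $M\neq0$ an $R$-module with a finite resolution $P$ by finitely generated projective modules of constant rank. For every minimal prime $\mathfrak p$ of $\operatorname{Supp}M$,*
$$\sum_i\operatorname{rank}P_i\ \ge\ 2^{\operatorname{ht}\mathfrak p}.$$
*If $R$ is local and $c=\operatorname{ht}\operatorname{ann}M$, then $\sum_i\beta_i(M)=2^c$ if and only if $M\cong R/(y_1,\dots,y_c)$ for a regular sequence $y_1,\dots,y_c$.*

**Theorem B.** *Let $R$ be a local ring of dimension $d$. Let $N\ne0$ be a finitely generated module of dimension $n$ and finite injective dimension. Then*
$$\sum_i\mu^i_R(N)\ \ge\ 2^{d-n}.$$
*Equality holds if and only if $\widehat N\cong\omega/(y_1,\dots,y_{d-n})\omega$, where $\omega$ is the canonical module of $\widehat R$ and $y_1,\dots,y_{d-n}$ is an $\widehat R$-regular sequence.*

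Both follow from a theorem on complexes. Let $(R,\mathfrak m,k)$ be local of dimension $d$. Following [VW], a *tiny complex* is a non-exact complex
$$F:\quad 0\to F_d\to\cdots\to F_0\to0$$
of finite free modules with finite length homology. It is *minimal* if $\partial F\subseteq\mathfrak mF$. We write $\operatorname{Kos}$ for Koszul complexes.

**Theorem C.** *Every tiny complex $F$ over a local ring $R$ of dimension $d$ satisfies $\sum_i\operatorname{rank}F_i\ge2^d$. If equality holds, then:*

1. *$\operatorname{rank}F_i=\binom di$ for all $i$, and $H_0(F)\cong R/(\mathbf y)$ for a system of parameters $\mathbf y$.*
2. *If $R$ is Cohen–Macaulay, then $F\cong\operatorname{Kos}(\mathbf y;R)$. More generally, $F\otimes_RR'\cong\operatorname{Kos}(\mathbf y;R')$ for every quasi-local $R$-algebra $R'$ on which all systems of parameters of $R$ are regular sequences.*

The *extended total rank conjecture* of [VW] asserts that equality forces $F$ itself to be a Koszul complex. Theorem C proves this for all Cohen–Macaulay rings. Example 7.1 shows that it is false without that hypothesis. The statements on equality are new in equal characteristic as well.

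### Method and credit

Walker's idea is to compute the Euler characteristic of the symmetric square of $F$ with the Adams operation $\psi^2$, and to bound it by the homology of $F\otimes F$. Three things are needed to carry this out over all rings.

The first is a length function for which tiny complexes are acyclic and $\psi^2$ acts by $2^d$. We use the perfectoid normalized length of Cai, Lee, Ma, Schwede and Tucker [CLMST]. That its Euler characteristic is controlled by descent in rational $K$-theory was discovered in recent work of OpenAI [OA] and Ma; see [Ma, §2] and the references there. Propositions 4.1 and 4.2 are in substance due to them, and we derive both from published results. For odd residue characteristic, the inequality then follows by Walker's argument.

The second is a substitute for the splitting of $F\otimes F$ into symmetric and exterior parts. In mixed characteristic $(0,2)$ there is no such splitting, and the Frobenius exact sequence used in [VW] does not exist. Our substitute is Proposition 5.1, which holds in every characteristic.

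The third is an argument for the case of equality that works modulo modules of normalized length zero. It is given in Section 6.

Tensor products are over $R$ unless indicated otherwise, and $X[j]_i=X_{i-j}$.

## 2. Reduction to a cover of a regular ring

**Setting (∗).** The field $k$ is algebraically closed of characteristic $p>0$, and $d\ge1$. The ring $A$ is either $k[[x_1,\dots,x_d]]$, or $W(k)[[x_2,\dots,x_d]]$ with $x_1=p$. The ring $R$ is the integral closure of $A$ in a finite normal extension $L$ of $\operatorname{Frac}A$, and $G=\operatorname{Aut}(L/\operatorname{Frac}A)$.

Such an $R$ is a complete local domain of dimension $d$, finite over $A$, with residue field $k$.

**Lemma 2.1.** *If $F$ is a minimal tiny complex over a local ring $R$ of dimension $d\ge1$, then there is a minimal tiny complex with the same ranks over a $d$-dimensional ring as in* (∗).

*Proof.* A nonzero bounded minimal complex is not exact, by Nakayama's lemma. Also, $H_0\operatorname{Hom}(F,F)$ has finite length. So there is a system of parameters $z_1,\dots,z_d$ such that multiplication by each $z_j$ is null-homotopic on $F$.

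Suppose first that $R\supseteq\mathbb Q$. We use Hochster's finiteness theorem [BH, Theorem 8.4.1]. It says that if a system of polynomial equations over $\mathbb Z$ has a solution in $R$ whose first $d$ coordinates form a system of parameters, then it has such a solution in a local ring of prime characteristic. Apply it to the equations
$$\partial^2=0,\qquad \partial\sigma_j+\sigma_j\partial=z_j\cdot\mathrm{id},\qquad a^e=\sum_jc_{a,j}z_j .$$
Here $a$ runs over the matrix entries of $\partial$, the $\sigma_j$ are homotopies, and $e$ is a fixed large integer. The new solution is a minimal tiny complex with the same ranks. We may therefore assume that the residue characteristic is positive.

Minimal tiny complexes are preserved by base change along a local map $R\to R_1$ such that $\dim R_1=d$ and $R_1/\mathfrak mR_1$ has finite length. First pass to a complete flat extension with algebraically closed residue field. Then factor out a minimal prime of dimension $d$. By Cohen's theorem the resulting domain is finite over a ring $A$ as in (∗). Finally, pass to its integral closure in a normal closure of its fraction field over $\operatorname{Frac}A$. ∎

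Until the end of §6.2 we work in Setting (∗).

## 3. Normalized length

In mixed characteristic, let $A_\infty$ be the $p$-adic completion of $A[x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]$, and let
$$B=(R\otimes_AA_\infty)_{\mathrm{perfd}}$$
be the perfectoidization of Bhatt and Scholze [BS]. In characteristic $p$, let $A_\infty$ and $B$ be the perfections of $A$ and $R$. In both cases, functoriality gives an action of $G$ on $B$ by $A_\infty$-algebra automorphisms, compatible with its action on $R$.

Let $\lambda$ be Faltings' normalized length. It is defined on $A_\infty$-modules killed by a power of $\mathfrak m_A$, and takes values in $[0,\infty]$. We use three known facts.

* **(L1)** $\lambda$ is additive in short exact sequences.
* **(L2)** $0<\lambda(B/\mathfrak mB)<\infty$.
* **(L3)** $\lambda(H_i(\operatorname{Kos}(\mathbf z;B)))=0$ for $i>0$ and every system of parameters $\mathbf z$ of $R$.

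For (L1) see [CLMST, §2.2]. In mixed characteristic, (L2) is [CLMST, Corollary 4.0.18 and Proposition 4.0.20], and (L3) is [CLMST, Corollary 4.0.4 and Proposition 4.0.10].

In characteristic $p$, the number in (L2) is the Hilbert–Kunz multiplicity of $R$ [CLMST]. For (L3), write $B=\varinjlim_q R^{1/q}\otimes_{A^{1/q}}A_\infty$. The $i$-th Koszul homology of the $q$-th term has normalized length
$$q^{-d}\operatorname{length}H_i(\operatorname{Kos}(z_1^q,\dots,z_d^q;R)).$$
This tends to $0$ for $i>0$ by [Ro, Theorem 7.3.5]. Since $\lambda$ is the supremum of its values on finitely generated submodules, (L3) follows.

Call a $B$-module *null* if it is killed by a power of $\mathfrak m$ and has normalized length $0$. Null modules form a Serre subcategory.

Let $\mathcal P$ be the class of bounded complexes of finite free $R$-modules with finite length homology. A power of $\mathfrak m$ acts null-homotopically on each $P\in\mathcal P$, so we can define
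$$h_i(P)=\lambda\big(H_i(P\otimes B)\big).$$
The next lemma uses a standard device; compare [Ma, §2].

**Lemma 3.1.** *For $P\in\mathcal P$, all $h_i(P)$ are finite. If $H_i(P\otimes k)=0$ for $i>m$, then $h_i(P)=0$ for $i>m-d$.*

*Proof.* We may assume that $P$ is minimal, so that $\operatorname{rank}P_i=\dim_kH_i(P\otimes k)$. Choose a system of parameters $\mathbf z$ whose members act null-homotopically on $P$. Forming one mapping cone at a time gives
$$P\otimes\operatorname{Kos}(\mathbf z;R)\cong\bigoplus_jP[j]^{\oplus\binom dj}.$$
Thus $H_i(P\otimes B)$ is a summand of $H_{i+d}(P\otimes\operatorname{Kos}(\mathbf z;B))$. Filtering by the degree in $P$ and using (L3), we obtain
$$h_i(P)\le\operatorname{rank}(P_{i+d})\,\lambda(B/\mathbf zB).$$
Finally, $\lambda(B/\mathbf zB)\le\operatorname{length}(R/\mathbf zR)\,\lambda(B/\mathfrak mB)<\infty$. ∎

Let $K_0^{\mathfrak m}(R)$ be the Grothendieck group of $\mathcal P$. By (L1), the formula
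$$\chi(P)=\sum_i(-1)^ih_i(P)$$
defines a homomorphism $\chi:K_0^{\mathfrak m}(R)\to\mathbb R$.

For $g\in G$, let $g^*P$ be obtained by applying $g$ to the matrices of $P$. Applying $g$ to coordinates gives an $A_\infty$-linear isomorphism $P\otimes B\cong g^*P\otimes B$. Hence
$$\chi(g^*P)=\chi(P).\tag{1}$$

## 4. The second Adams operation

### 4.1. Quadratic functors

For a finite free module $V$, let $\tau$ be the involution of $T(V)=V\otimes V$ that exchanges the factors. Put
$$S(V)=\operatorname{coker}(1-\tau),\qquad\Gamma(V)=\ker(1-\tau),\qquad\Lambda(V)=\operatorname{im}(1-\tau)\cong\textstyle\bigwedge^2V.$$
These modules are finite free, and their formation commutes with base change. The map $1+\tau$ induces a natural map $\nu:S(V)\to\Gamma(V)\subseteq T(V)$.

Let $F$ be a tiny complex. Apply these functors levelwise to the simplicial module corresponding to $F$ under the Dold–Kan correspondence, and normalize. We denote the resulting complexes by $T,S,\Gamma,\Lambda$. The following facts are standard; see [DP] or [VW, §2.1].

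* The four complexes belong to $\mathcal P$ and lie in degrees $0,\dots,2d$. Their formation commutes with base change.
* $T$ is homotopy equivalent to $F\otimes F$, and $\tau$ acts on $H_0(T)=H_0(F)\otimes H_0(F)$ by exchanging the factors.
* For an additive functor, the same construction just applies the functor to each term of $F$.

The construction is exact in the functor, so there are degreewise split exact sequences
$$0\to\Lambda\to T\to S\to0,\qquad0\to\Gamma\to T\xrightarrow{1-\tau}\Lambda\to0.\tag{2}$$

Gillet and Soulé [GS, §4] constructed an additive endomorphism $\psi^2$ of $K_0^{\mathfrak m}(R)$ that commutes with automorphisms of $R$ and satisfies
$$\psi^2[F]=[T]-2[\Lambda]=2[S]-[T],\qquad\psi^2\kappa=2^d\kappa,\tag{3}$$
where $\kappa=[\operatorname{Kos}(x_1,\dots,x_d;R)]$.

### 4.2. Descent

Write $K$ for nonconnective $K$-theory and $KH$ for homotopy $K$-theory. We use the following results.

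* **(K1)** $K$ and $KH$ satisfy Zariski descent on Noetherian schemes. The group $K_0^{\mathfrak m}(R)$ is $\pi_0$ of the fibre of $K(\operatorname{Spec}R)\to K(\operatorname{Spec}R\smallsetminus\{\mathfrak m\})$ [TT], [We2].
* **(K2)** For a ring $C$, the natural map $NK_*(C)[1/p]\to NK_*(C[1/p])$ is an isomorphism [We1]. There is a natural convergent spectral sequence $N^sK_t(C)\Rightarrow KH_{s+t}(C)$, with $s\ge0$, whose edge map is $K\to KH$ [We2].
* **(K3)** $KH_{\mathbb Q}$ satisfies descent for the $h$-topology on schemes of finite type over an excellent ring of finite dimension. Indeed, $KH$ is represented by the motivic spectrum $KGL$ [Ci], the spectrum $KGL_{\mathbb Q}$ is a Beilinson motive, and Beilinson motives satisfy $h$-descent [CD, §§14.2–14.3].

**Proposition 4.1.** *Every $G$-invariant element of $K_0^{\mathfrak m}(R)_{\mathbb Q}$ is a rational multiple of $\kappa$.*

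*Proof.* Let $\Phi$ be the fibre of $K_{\mathbb Q}\to KH_{\mathbb Q}$. By (K2), the map $\Phi(Z)\to\Phi(Z[1/p])$ is an equivalence for affine $Z$. By (K1), it is an equivalence for all separated Noetherian $Z$.

Since $p\in\mathfrak m$, the spectrum and the punctured spectrum of $R$ agree after inverting $p$. Thus $K_{\mathbb Q}$ and $KH_{\mathbb Q}$ with support in the closed point coincide. The same holds for $A$.

Let $X$ be the spectrum or the punctured spectrum of $A$, and let $Y$ be its preimage in $\operatorname{Spec}R$. Since $A$ is normal and the field extension is normal, $G$ acts transitively on the geometric fibres of $Y\to X$. Thus
$$Y\to X\qquad\text{and}\qquad G\times Y\to Y\times_XY$$
are finite and surjective, hence are $h$-coverings. It follows that $X=Y/G$ as $h$-sheaves.

Consequently, the sheaf of $\mathbb Q$-vector spaces generated by $X$ is the summand of the one generated by $Y$ that is cut out by averaging over $G$. By (K3), $KH_*(X)_{\mathbb Q}\cong KH_*(Y)_{\mathbb Q}^G$.

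Taking $G$-invariants is exact on rational vector spaces. Comparing the two localization sequences therefore gives
$$K_0^{\mathfrak m_A}(A)_{\mathbb Q}\ \cong\ K_0^{\mathfrak m}(R)_{\mathbb Q}^G.$$
Since $A$ is regular, the left side is generated by the Koszul complex on $x_1,\dots,x_d$. ∎

**Proposition 4.2.** *For all $\alpha\in K_0^{\mathfrak m}(R)$, we have $\chi(\psi^2\alpha)=2^d\chi(\alpha)$.*

*Proof.* Both sides are $G$-invariant linear functions of $\alpha\in K_0^{\mathfrak m}(R)_{\mathbb Q}$, by (1). So we may replace $\alpha$ by its average over $G$. That average is a multiple of $\kappa$, and (3) applies. ∎

## 5. Bounding the symmetric square

Keep the tiny complex $F$ and the complexes of §4.1. Put
$$V_t=H_t(T\otimes B),\qquad u_t=\lambda\big((1-\tau)V_t\big),\qquad v_t=\lambda\big((1+\tau)V_t\big).$$

**Proposition 5.1.** *In every characteristic,*
$$\chi(S)\ \le\ \sum_{t\text{ even}}\big(h_t(T)-u_t\big)-\sum_{t\text{ odd}}v_t.$$

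When $2$ is invertible, $S$ is a summand of $T$ and this is an equality. In general we compare $S$ with the homotopy orbits of $\tau$ on $T$.

*Proof.* **Step 1: the cone of the norm.** Let $C$ be the mapping cone of $\nu:S\to\Gamma$. We claim that
$$\chi(C)=0,\qquad h_i(C)=0\quad\text{for }i\notin\{0,1\}.\tag{4}$$
By (2), $\chi(S)=\chi(T)-\chi(\Lambda)=\chi(\Gamma)$, which gives the first assertion. For the second, Lemma 3.1 reduces us to showing that $H_i(C\otimes k)=0$ for $i>d+1$.

If $p\ne2$, then $\nu$ is an isomorphism. Suppose $p=2$, and let $V$ be a $k$-vector space with basis $(e_i)$. The kernel of $\nu:S(V)\to\Gamma(V)$ has basis $(e_i^2)$, and its cokernel has basis $(e_i\otimes e_i)$. Both are the Frobenius twist of $V$, which is an additive functor.

Hence the kernel and cokernel of the chain map $\nu\otimes k$ lie in degrees $0,\dots,d$. Its cone therefore has no homology above degree $d+1$. This proves (4).

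**Step 2: homotopy orbits.** Let $D$ be the total complex of
$$T\xleftarrow{\,1-\tau\,}T\xleftarrow{\,1+\tau\,}T\xleftarrow{\,1-\tau\,}T\xleftarrow{\,1+\tau\,}\cdots,$$
with columns numbered $0,1,2,\dots$. We claim that
$$\chi(S)=\sum_{i=0}^{2d}(-1)^i\lambda\big(H_i(D\otimes B)\big).\tag{5}$$

For $j\ge0$, let $D^{(j)}$ be the total complex of
$$T\xleftarrow{\,1-\tau\,}T\xleftarrow{\,1+\tau\,}\cdots\xleftarrow{\,1-\tau\,}T\xleftarrow{\ \nu\ }S,$$
with $T$ in columns $0,\dots,2j-1$ and $S$ in column $2j$. Thus $D^{(0)}=S$, and each $D^{(j)}$ lies in $\mathcal P$. The projection $T\to S$ gives surjections $D\to D^{(j)}\to D^{(j-1)}$. All the short exact sequences of complexes in this step are degreewise split, so they remain exact after tensoring with $B$.

The kernel of $D^{(j)}\to D^{(j-1)}$ is the total complex of
$$\Lambda\xleftarrow{\,1-\tau\,}T\xleftarrow{\ \nu\ }S,$$
placed in columns $2j-2,\,2j-1,\,2j$. It contains the subcomplex $(\Gamma\leftarrow S)\cong C[2j-1]$. By (2), the quotient is a shifted cone of the identity of $\Lambda$, which is contractible.

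By (4), this kernel has Euler characteristic $0$. After tensoring with $B$, its homology is null outside degrees $2j-1$ and $2j$. Induction on $j\le d$ now gives
$$\chi(D^{(d)})=\chi(S),\qquad h_i(D^{(d)})=0\quad\text{for }i>2d.\tag{6}$$

The kernel of $D\to D^{(d)}$ is the total complex of $\Lambda\leftarrow T\leftarrow T\leftarrow\cdots$, beginning in column $2d$. It contains $\Gamma\leftarrow T\leftarrow\cdots$, beginning in column $2d+1$, again with contractible quotient. So its tensor product with $B$ has no homology in degrees $\le2d$. Therefore
$$H_i(D\otimes B)\cong H_i(D^{(d)}\otimes B)\qquad\text{for }i\le2d.$$
Together with (6), this proves (5).

**Step 3: a truncated Euler characteristic.** Filtering $D\otimes B$ by columns gives a first quadrant spectral sequence
$$E^2_{s,t}=H_s(\mathbb Z/2,V_t)\ \Longrightarrow\ H_{s+t}(D\otimes B).$$
All its terms have finite normalized length. For $r\ge2$, put
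$$e_r=\sum_{s+t\le2d}(-1)^{s+t}\lambda(E^r_{s,t}).$$

In passing from $E^r$ to $E^{r+1}$, a differential between total degrees $\le2d$ does not change this sum. A differential from total degree $2d+1$ to total degree $2d$ decreases it by the length of its image, because $2d$ is even. Thus $e_{r+1}\le e_r$, and (5) gives
$$\chi(S)=e_\infty\le e_2.$$

The module $E^2_{s,t}$ is the $s$-th homology of
$$V_t\xleftarrow{1-\tau}V_t\xleftarrow{1+\tau}V_t\xleftarrow{1-\tau}\cdots.$$
Hence
$$\lambda(E^2_{0,t})=h_t(T)-u_t,\qquad\lambda(E^2_{s,t})=h_t(T)-u_t-v_t\quad(s\ge1).$$
So $\sum_{s=0}^{2d-t}(-1)^s\lambda(E^2_{s,t})$ equals $h_t(T)-u_t$ for even $t$, and equals $v_t$ for odd $t$. Thus $e_2$ is the right side of the asserted inequality. ∎

## 6. Proof of Theorem C

### 6.1. The inequality in Setting (∗)

Let $F$ be a minimal tiny complex. Put
$$b_i=\operatorname{rank}F_i,\qquad b=\sum_ib_i,\qquad Q=H_0(F\otimes B),\qquad\ell=\lambda(Q).$$
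By Lemma 3.1, $h_i(F)=0$ for $i>0$. Hence $\chi(F)=\ell<\infty$.

If $j$ is least with $F_j\neq0$, then $H_j(F\otimes B)$ surjects onto $B/\mathfrak mB$, so $h_j(F)>0$ by (L2). Hence $j=0$ and $\ell>0$. Since $d\ge1$, the complex $F$ is exact over $\operatorname{Frac}R$, so $\sum_i(-1)^ib_i=0$.

The cone of the augmentation $F\otimes B\to Q$ has null homology. This remains true after tensoring with a bounded complex of finite free modules. Since $T\simeq F\otimes F$, we obtain
$$h_t(T)=\lambda\big(H_t(F\otimes Q)\big)\le b_t\ell,\qquad\chi(T)=\ell\sum_t(-1)^tb_t=0.\tag{7}$$

By (3) and Proposition 4.2, $2\chi(S)=2^d\ell$. Proposition 5.1 and (7) now give
$$2^{d-1}\ell=\chi(S)\le\sum_{t\text{ even}}\big(h_t(T)-u_t\big)\le\sum_{t\text{ even}}b_t\ell=\frac b2\,\ell.\tag{8}$$
Therefore $b\ge2^d$.

### 6.2. Equality in Setting (∗)

Assume $b=2^d$. Then (8) forces
$$u_0=0,\qquad\lambda\big(H_2(F\otimes Q)\big)=\lambda(F_2\otimes Q).\tag{9}$$
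We show that $b_j=\binom dj$ for all $j$. The argument is modelled on the theorem of Ferrand and Vasconcelos on ideals with free conormal module [BH, Theorem 2.2.8].

**Step 1: $b_0=1$.** By minimality, $V_0$ surjects $\tau$-equivariantly onto $F_0\otimes F_0\otimes B/\mathfrak mB$. The image of $1-\tau$ on the latter module has length $\binom{b_0}2\lambda(B/\mathfrak mB)$. Since $u_0=0$, we get $b_0=1$.

Put $n=b_1$. Let $f_1,\dots,f_n$ be the entries of $\partial_1$, and let $I$ be the ideal they generate. Then $Q=B/IB$. As $I$ is $\mathfrak m$-primary, $n\ge d$.

**Step 2: operators on $Q$.** Let $\mathcal A$ be the Serre quotient of the category of $B$-modules by the null modules. It is an $R$-linear abelian category.

Let $Z$ be the kernel of $(f_1,\dots,f_n):B^n\to IB$. Let $\pi_i:B^n\to Q$ be the $i$-th coordinate, reduced modulo $IB$. By (9), the image of $\partial_2\otimes Q$ is null. Also
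$$Z/\operatorname{im}(\partial_2\otimes B)=H_1(F\otimes B)$$
is null. Hence $\pi_i(Z)$ is null, and in $\mathcal A$ the map $\pi_i$ factors through a morphism
$$\delta_i:IB\to Q.$$

The complex $E=(IB\hookrightarrow B)$, in degrees $1$ and $0$, is quasi-isomorphic to $Q$. So the chain map $\delta_i:E\to Q[1]$ defines a morphism
$$\theta_i:Q\to Q[1]\qquad\text{in }D^b(\mathcal A).$$

Let $U=\operatorname{Kos}(f_1,\dots,f_n;R)$, and let $\varepsilon:U\otimes B\to Q$ be the augmentation. Let $\iota_i:U\to U[1]$ be contraction with the $i$-th dual basis vector; it is a chain map.

The map $\varepsilon$ factors through $E$, by the identity in degree $0$ and by $B^n\to IB$ in degree $1$. Thus $\theta_i\varepsilon$ and $\varepsilon[1]\,\iota_i$ are both represented by the chain map whose only component is $\pi_i$. So they are equal.

For $J\subseteq\{1,\dots,n\}$ with $|J|=j$, compose these maps in a fixed order. This gives $\theta_J:Q\to Q[j]$ and $\iota_J:U\to U[j]$ with
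$$\theta_J\,\varepsilon=\varepsilon[j]\,\iota_J.\tag{10}$$

**Step 3: $b_j\ge\binom nj$.** The functor $F\otimes-$ acts on $D^b(\mathcal A)$. The augmentation $F\otimes B\to Q$ is a quasi-isomorphism over $\mathcal A$, and $IQ=0$. Hence there are isomorphisms in $\mathcal A$
$$H_j(F\otimes U\otimes B)\cong H_j(U\otimes Q)=U_j\otimes Q,$$
compatible up to sign with the contractions.

Apply $H_j(F\otimes-)$ to (10). Since $H_0(F\otimes\varepsilon)$ is the identity of $Q$, the composite
$$U_j\otimes Q\xrightarrow{\ \varepsilon\ }H_j(F\otimes Q)\xrightarrow{\ \theta_J\ }H_0(F\otimes Q)=Q$$
is, up to sign, the projection onto the coordinate indexed by $J$. This holds for every $J$ of size $j$, so the first map is a monomorphism in $\mathcal A$. Therefore
$$\binom nj\ell\le\lambda\big(H_j(F\otimes Q)\big)\le b_j\ell.$$

Thus $b_j\ge\binom nj\ge\binom dj$ for all $j$. Since $\sum_jb_j=2^d$, we conclude that $b_j=\binom dj$.

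### 6.3. Arbitrary local rings

Theorem C is trivial for $d=0$, so let $d\ge1$. A tiny complex is the direct sum of a minimal tiny complex and a contractible one. Lemma 2.1 and §6.1 give the inequality.

If equality holds, then $F$ is minimal. Lemma 2.1 and §6.2 give $\operatorname{rank}F_i=\binom di$. In particular, $H_0(F)=R/(y_1,\dots,y_d)$ with all $y_i\in\mathfrak m$. This module has finite length, so $\mathbf y$ is a system of parameters. This proves part 1.

Let $R'$ be as in part 2. Choose a system of parameters $\mathbf z$ acting null-homotopically on $F$. As in Lemma 3.1, $H_i(F\otimes R')$ is a summand of
$$H_{i+d}(F\otimes\operatorname{Kos}(\mathbf z;R'))\cong H_{i+d}(F\otimes R'/\mathbf zR'),$$
which vanishes for $i>0$.

Since $\mathbf yR'\ne R'$, the ideal $\mathfrak mR'$ lies in the maximal ideal of $R'$. So $F\otimes R'$ and $\operatorname{Kos}(\mathbf y;R')$ are both minimal resolutions of $R'/\mathbf yR'$ by finite free modules. They are therefore isomorphic. ∎

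## 7. Betti numbers and Bass numbers

**Proof of Theorem A.** The module $M_{\mathfrak p}$ has finite length. By the Auslander–Buchsbaum formula, its projective dimension is at most $\dim R_{\mathfrak p}$. Its minimal resolution is therefore a tiny complex, and it is a summand of $P_{\mathfrak p}$. Theorem C gives the inequality.

Suppose $R$ is local and $\sum_i\beta_i(M)=2^c$. Let $\mathfrak p$ be any minimal prime of $\operatorname{Supp}M$ of height $c$. Since $\beta_i(M)\ge\beta_i(M_{\mathfrak p})$, Theorem C gives
$$\beta_i(M)=\beta_i(M_{\mathfrak p})=\binom ci.\tag{11}$$
So $M\cong R/I$ with $I$ generated by $c$ elements. By Krull's theorem, every minimal prime of $I$ has height $c$, so (11) holds for all of them.

Let $\mathfrak q\supseteq I$ be prime, and choose a minimal prime $\mathfrak p\subseteq\mathfrak q$ of $I$. Then
$$\operatorname{depth}R_{\mathfrak q}\ge\operatorname{pd}M_{\mathfrak q}\ge\operatorname{pd}M_{\mathfrak p}=c.$$
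Thus $I$ has grade $c$, and its $c$ generators form a regular sequence. The converse follows from the Koszul resolution. ∎

**Proof of Theorem B.** We may assume $R$ is complete. By the Bass conjecture, a theorem of Peskine–Szpiro, Hochster and Roberts [BH, §9.6], the ring $R$ is Cohen–Macaulay.

By Sharp's theorem [Sh], the module $M=\operatorname{Hom}(\omega,N)$ has finite projective dimension, and $N\simeq\omega\otimes^{\mathbf L}M$. If $F$ is the minimal resolution of $M$, then
$$\mathbf R\!\operatorname{Hom}(k,N)\simeq\mathbf R\!\operatorname{Hom}(k,\omega)\otimes F\simeq(k\otimes F)[-d].$$
Hence $\mu^i(N)=\beta_{d-i}(M)$.

The modules $M$ and $N$ have the same support, so $\operatorname{ht}\operatorname{ann}M=d-n$. Theorem A gives the inequality. It also shows that equality forces $M\cong R/(\mathbf y)$ for a regular sequence $\mathbf y$, so that $N\cong\omega/\mathbf y\omega$. Conversely, the same computation with $F=\operatorname{Kos}(\mathbf y;R)$ shows that the Bass numbers of $\omega/\mathbf y\omega$ sum to $2^{d-n}$. ∎

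**Example 7.1.** *A tiny complex of total rank $2^d$ need not be a Koszul complex, even over a complete domain.*

Let $R=k[[s^4,s^3t,st^3,t^4]]$, with parameters $x=s^4$ and $y=t^4$. The element $u=1+s^2t^2$ is a unit of the normalization of $R$, and $ux,uy\in R$. Consider
$$0\longrightarrow R\xrightarrow{\ \binom{-uy}{\ ux}\ }R^2\xrightarrow{\ (x\ \ y)\ }R\longrightarrow0.$$
Away from the closed point, $R$ agrees with its normalization, and there this complex is isomorphic to $\operatorname{Kos}(x,y)$. So it is tiny, of total rank $4$.

In a Koszul complex on two elements, the entries of the two differentials generate the same ideal. Here they do not. Indeed, $ux-x=s^6t^2$ is not in the monomial ideal $(x,y)R$, because $s^2t^2\notin R$.

Thus the base change in part 2 of Theorem C cannot be omitted.
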